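\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newcommand\RR{{\mathbb R}}
\newcommand\ZZ{{\mathbb Z}}
\newcommand\ip{{\langle\cdot\,,\cdot\rangle}}
\newcommand{\cd}{\mathop{\rm cd}}
\newcommand{\im}{\mathop{\rm im}}
\newcommand\proof{{\sl Proof. }}
\newcommand{\qed}{\hspace*{\fill}\hbox{$\Box$}\vspace{2ex}}
\newtheorem{theo}{Theorem}[section]
\newtheorem{pr}[theo]{Proposition}
\newtheorem{re}[theo]{Remark}
\newtheorem{co}[theo]{Corollary}
\newtheorem{lm}[theo]{Lemma}
\begin{document}
\title{Closed flat manifolds of index two are aspherical}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We prove that the universal covering of a closed flat pseudo-Riemannian manifold
of signature $(2,n)$ is diffeomorphic to $\RR^{n+2}$. Nothing is assumed about
completeness or about the developing map. Moreover, we show that such a manifold
is geodesically complete if and only if its fundamental group has no non-abelian
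free subgroup. In signature $(2,2)$ it is complete as soon as the centre of this
group is non-trivial.
\end{abstract}

\section{Introduction}

Geodesic completeness is one of the basic questions about closed
pseudo-Riemannian manifolds, already for flat ones. Recall that a metric has
signature $(p,q)$ if its maximal negative and positive definite subspaces have
dimension $p$ and $q$, respectively. The number $p$ is called the index. A
conjecture of Markus says that a closed affine manifold with parallel volume is
complete. In particular, it predicts that closed flat pseudo-Riemannian
manifolds are complete. For index $0$ this is the Hopf--Rinow theorem, and for
index $1$ it was proved by Carri\`ere \cite{Ca}.

For index $2$ the known results need additional hypotheses. Some of them restrict
the holonomy group: it has to be nilpotent \cite{FGH}, distal \cite{F}, or
solvable of rank at most the dimension \cite{GH2}. The others concern Kleinian
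manifolds, i.e.~quotients of open subsets of the flat model space. Tholozan
\cite{Th} proved that these are complete if the linear holonomy lies in
$U(1,k)$. Recently, Diaf, Galiay and Hanounah obtained the same conclusion in
signature $(2,2)$ \cite{DGH1} and for solvable holonomy \cite{DGH2}.

Without the Kleinian assumption one faces a more primitive problem. A complete
flat manifold is aspherical, but it is not clear that an arbitrary closed one
has this property. Choi \cite{Cho} established this topological form of the
Markus conjecture for affine manifolds of dimension three. Here we will
establish it for flat metrics of index two in all dimensions, and we will draw
conclusions about completeness.

The method is elementary. In Section \ref{SProd} we follow the developing map by
the orthogonal projection to a maximal positive definite subspace. We show that
the resulting map is a trivial fibre bundle, whether or not the manifold is
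complete. The dimension of its fibre is the index. A first application is given
in Section \ref{SDisc}: in any signature, completeness can be tested on one
maximal definite subspace of one tangent space.

For index two the fibre is an open surface. In Section \ref{STop} we deduce that
the universal covering is a Euclidean space and that the kernel of the holonomy
representation is a free group, which is either trivial or of infinite rank. In
Section \ref{SCrit} we combine this with theorems of Goldman and Hirsch
\cite{GH2} and of Abels, Margulis and Soifer \cite{AMS}. It turns out that
completeness depends on the fundamental group only. It holds if and only if this
group has no non-abelian free subgroup, see Theorem \ref{crit}.

In Section \ref{S4} we go further in dimension four. A closed flat manifold of
signature $(2,2)$ is complete if a finite index subgroup of its fundamental
group has non-trivial centre. This covers all flat metrics of this signature on
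compact complex surfaces and on four-manifolds with a circle action.

We do not prove the Markus conjecture for index two in full. By Theorem
\ref{crit}, what remains is precisely to exclude closed aspherical flat manifolds
whose fundamental group contains a non-abelian free subgroup.

\section{Developing maps and splittings}\label{SDev}

Throughout, $(M,g)$ is a connected closed flat manifold of signature $(p,q)$
with $p,q\ge1$. We put $m=p+q$ and $\Gamma=\pi_1(M)$. Let $(E,\ip)$ be a
pseudo-Euclidean vector space of the same signature. There are a local isometry
$D:\tilde M\to E$ of the universal covering and a homomorphism
$\rho:\Gamma\to O(E)\ltimes E$ such that $D\circ\gamma=\rho(\gamma)\circ D$ for
all $\gamma\in\Gamma$. We write
$$H:=\rho(\Gamma),\qquad N:=\ker\rho,\qquad \hat M:=N\backslash\tilde M\ .$$
The developing map $D$ descends to $\hat M$, where we denote it by the same
letter. The manifold $M$ is complete if and only if $D:\tilde M\to E$ is a
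diffeomorphism. This property is insensitive to finite coverings.

We will need three results of Goldman and Hirsch. They hold if the linear parts
of the elements of $H$ have determinant one, which can be achieved by passing to
a double covering.
\begin{enumerate}
\item[(G1)] The class of the parallel volume form lies in the image of the map
$H^m(H,\RR)\to H^m(M,\RR)$. In particular, $H^m(H,\RR)\ne0$, see \cite{GH1}.
\item[(G2)] The group $H$ does not preserve any non-empty proper real algebraic
subset of $E$, see \cite{GH2}, Section 2.
\item[(G3)] If $H$ is polycyclic of Hirsch length at most $m$, then $M$ is
complete, see \cite{GH2}, Theorem 3.5.
\end{enumerate}

We fix a smooth $g$-orthogonal splitting $TM=T_-\oplus T_+$ such that $g$ is
negative definite on $T_-$ and positive definite on $T_+$. For instance, one can
take the sums of the negative and of the positive eigenspaces of $g$ with respect
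to an auxiliary Riemannian metric. Then
$$g_0:=(-g|_{T_-})\oplus g|_{T_+}$$
is a Riemannian metric. We lift $T_\pm$ and $g_0$ to all coverings of $M$. Since
$M$ is closed, these lifts of $g_0$ are complete. Hence a vector field of bounded
$g_0$-length on a covering of $M$ has a complete flow.

Now let $E=E_-\oplus E_+$ be any orthogonal decomposition into a negative and a
positive definite subspace. We equip $E_\pm$ with the norm
$|y|=|\langle y,y\rangle|^{1/2}$ and write $D=D_-+D_+$ accordingly. Note that we
do not require any relation between this decomposition and the splitting of $TM$.

\begin{lm}\label{ineq}
Let $M'$ be $\tilde M$ or $\hat M$. For every $x\in M'$ the map
$dD_+:(T_+)_x\to E_+$ is an isomorphism. For all $v\in (T_+)_x$ we have
$$g_0(v,v)\le|dD_+(v)|^2,\qquad |dD_-(v)|\le|dD_+(v)|\ .$$
\end{lm}
\proof
Since $D$ is a local isometry and $g=g_0$ on $T_+$, we have
$$|dD_+(v)|^2=g_0(v,v)+|dD_-(v)|^2\ .$$
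This gives both inequalities and the injectivity of $dD_+$ on $(T_+)_x$. Both
$(T_+)_x$ and $E_+$ have dimension $q$.
\qed

\section{A product decomposition}\label{SProd}

The first inequality in Lemma \ref{ineq} is the classical reason why complete
spacelike hypersurfaces of Minkowski space are entire graphs, see e.g.~\cite{Ha}.
We apply it to the distribution $T_+$, which need not be integrable, and regard
$T_+$ as a connection in the sense of Ehresmann \cite{Eh}.

\begin{pr}\label{prod}
Let $M'$ be $\tilde M$ or $\hat M$, and put $S:=D_+^{-1}(0)\subset M'$. Then $S$
is a connected non-compact manifold of dimension $p$, and $D_-:S\to E_-$ is a
local diffeomorphism. There is a diffeomorphism
$$\Phi:E_+\times S\longrightarrow M'$$
such that, for all $z\in E_+$ and $s\in S$,
\begin{equation}\label{drift}
\Phi(0,s)=s,\qquad D_+(\Phi(z,s))=z,\qquad |D_-(\Phi(z,s))-D_-(s)|\le|z|\ .
\end{equation}
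\end{pr}
\proof
As $D$ is a local diffeomorphism, $S$ is a submanifold, and $D_-|_S$ is a local
diffeomorphism. By Lemma \ref{ineq}, for each $z\in E_+$ there is a unique section
$X_z$ of $T_+$ over $M'$ with $dD_+(X_z)=z$. It depends linearly on $z$ and
satisfies
$$g_0(X_z,X_z)\le|z|^2,\qquad |dD_-(X_z)|\le|z|\ .$$
Therefore its flow $\varphi^z_t$ is defined for all $t\in\RR$. Moreover,
$\varphi^z_t(x)$ is smooth in $(z,t,x)$, and
$$D_+(\varphi^z_t(x))=D_+(x)+tz,\qquad
|D_-(\varphi^z_t(x))-D_-(x)|\le|t|\,|z|\ .$$
We set $\Phi(z,s):=\varphi^z_1(s)$. Then (\ref{drift}) holds, and
$$M'\ni x\longmapsto\big(D_+(x),\,\varphi^{D_+(x)}_{-1}(x)\big)\in E_+\times S$$
is a smooth inverse of $\Phi$. It follows that $S$ is non-empty and connected.
Since $D_-(S)$ is open in $E_-$, the manifold $S$ cannot be compact.
\qed

A connected non-compact manifold of dimension $p$ is homotopy equivalent to a
complex of dimension at most $p-1$. Thus we obtain

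\begin{co}
The coverings $\tilde M$ and $\hat M$ are homotopy equivalent to CW-complexes of
dimension less than the index of $g$.
\end{co}

\begin{re}
{\rm
Compactness of $M$ entered only through the completeness of $g_0$. This weaker
property does not force the fibres to be complete. Consider
$\{(w,t)\in\RR^2\times\RR^2\mid w\ne0\}$ with the flat metric $g=2\,dw\cdot dt$
and the splitting given by $T_\pm=\{|w|^2dt=\pm dw\}$. Then
$g_0=|w|^{-2}|dw|^2+|w|^2|dt|^2$ is complete, but the fibres are punctured
planes. This is why we will need (G1) -- (G3) in addition to Proposition
\ref{prod}.}
\end{re}

\section{Definite discs}\label{SDisc}

In this section the signature is still arbitrary. We show that the existence of
geodesics in a maximal definite subspace controls their existence in all other
directions.

\begin{pr}\label{diamond}
Let $x\in M$, let $U\subset T_xM$ be a negative definite subspace of dimension
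$p$, and let $0<R\le\infty$. If $\exp_x$ is defined on $\{u\in U\mid|u|<R\}$,
then it is defined on
$$Q:=\{u+u'\mid u\in U,\ u'\in U^\perp,\ |u|+|u'|<R\}\ .$$
\end{pr}
\proof
We choose a lift $\tilde x\in\tilde M$ of $x$ and normalise $D$ such that
$D(\tilde x)=0$. We identify $T_xM$ with $E$ by means of $dD_{\tilde x}$ and take
$E_-=U$, $E_+=U^\perp$. Let $S$ and $\Phi$ be as in Proposition \ref{prod} for
$M'=\tilde M$. Denote by $B\subset E_-$ the open ball of radius $R$. The map
$\sigma:=\exp_{\tilde x}|_B$ satisfies $D\circ\sigma={\rm id}_B$. Hence it is an
open embedding of $B$ into $S$. Consequently,
$$W:=D^{-1}(Q)\cap\Phi(E_+\times\sigma(B))$$
is an open subset of $\tilde M$ which contains $\tilde x$.

We claim that $D:W\to Q$ is proper. Let $K\subset Q$ be compact. There is
$r<R$ such that $|u|+|u'|\le r$ on $K$. Suppose that $y=\Phi(z,\sigma(u))$
satisfies $D(y)\in K$. Then (\ref{drift}) yields
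$$|z|\le r,\qquad |u|=|D_-(\sigma(u))|\le|D_-(y)|+|D_+(y)|\le r\ .$$
Thus $W\cap D^{-1}(K)$ is the intersection of $D^{-1}(K)$ with the compact set
$\{\Phi(z,\sigma(u))\mid |z|\le r,\ |u|\le r\}$. This proves the claim.

Being a proper local diffeomorphism, $D:W\to Q$ is a covering. Since $Q$ is
convex, this covering has a section through $\tilde x$. The section is a local
isometry, so it maps the segments in $Q$ starting at $0$ to geodesics starting at
$\tilde x$.
\qed

\begin{co}\label{oneplane}
Suppose that there are a point $x\in M$ and a subspace $U\subset T_xM$, either
negative definite of dimension $p$ or positive definite of dimension $q$, on
which $\exp_x$ is defined. Then $M$ is complete.
\end{co}
\proof
Replacing $g$ by $-g$ if necessary, we may assume that $U$ is negative definite.
Proposition \ref{diamond} with $R=\infty$ provides a section $\tau:E\to\tilde M$
of $D$. Its image is open. It is also closed, since it is the fixed point set of
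$\tau\circ D$. Hence $D$ is a diffeomorphism.
\qed

In particular, $M$ is complete if all timelike geodesics through a single point
are complete.

\section{Topology in the case of index two}\label{STop}

From now on we assume that $g$ has signature $(2,n)$. Thus $m=n+2$.

\begin{theo}\label{asph}
Let $(M,g)$ be a closed flat manifold of signature $(2,n)$. Then $\tilde M$ is
diffeomorphic to $\RR^{n+2}$. In particular, $M$ is aspherical. The kernel $N$ of
the holonomy representation is a free group.
\end{theo}
\proof
By Proposition \ref{prod} we have $\tilde M\cong\RR^n\times\tilde S$ and
$\hat M\cong\RR^n\times\hat S$ for connected non-compact surfaces $\tilde S$ and
$\hat S$. The surface $\tilde S$ is simply connected, hence diffeomorphic to
$\RR^2$. Furthermore, $N\cong\pi_1(\hat M)\cong\pi_1(\hat S)$, and the fundamental
group of a non-compact surface is free.
\qed

It follows that $\Gamma$ is a Poincar\'e duality group of dimension $m$. In
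particular, its cohomological dimension $\cd\Gamma$ equals $m$. This restricts
$N$ further.

\begin{pr}\label{kernel}
The group $N$ is either trivial or free of infinite rank.
\end{pr}
\proof
We use the following two facts.
\begin{enumerate}
\item[(a)] If $F$ is a non-trivial finitely generated free normal subgroup of a
group $G$ and $\cd (G/F)<\infty$, then $\cd G=1+\cd (G/F)$. This is a special
case of a theorem of Fel'dman, see \cite{B2}, Theorem 5.5.
\item[(b)] A finitely generated subgroup of $GL(k,\RR)$ has finite virtual
cohomological dimension if the Hirsch lengths of its finitely generated unipotent
subgroups are bounded. This is due to Alperin and Shalen \cite{AS}.
\end{enumerate}
Assume that $N$ is non-trivial and finitely generated. We view $H$ as a subgroup
of $GL(m+1,\RR)$. By Selberg's lemma it has a torsion-free subgroup of finite
index whose elements have determinant one. We replace $\Gamma$ by the preimage of
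this subgroup, which does not change $N$.

Let $L\subset H$ be finitely generated and unipotent. Its Hirsch length equals
$\cd L$, and (a) gives
$$1+\cd L=\cd\rho^{-1}(L)\le\cd\Gamma=m\ .$$
By (b) the virtual cohomological dimension of $H$ is finite. Since $H$ is
torsion-free, Serre's theorem shows that $\cd H<\infty$. Now we can apply (a) to
$\Gamma$ itself and obtain $\cd H=m-1$. This contradicts (G1).
\qed

\section{A completeness criterion}\label{SCrit}

\begin{theo}\label{crit}
For a closed flat manifold $(M,g)$ of signature $(2,n)$ the following conditions
are equivalent:
\begin{enumerate}
\item[(i)] $M$ is geodesically complete.
\item[(ii)] $\Gamma$ is virtually polycyclic.
\item[(iii)] $\Gamma$ has no non-abelian free subgroup.
\item[(iv)] $H$ is virtually solvable and $N$ is finitely generated.
\item[(v)] For some $x\in M$ the map $\exp_x$ is defined on some negative
definite plane in $T_xM$.
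\end{enumerate}
\end{theo}
\proof
The equivalence of $(i)$ and $(v)$ follows from Corollary \ref{oneplane}. For the
other implications we recall a theorem of Bieri \cite{B1}: a solvable Poincar\'e
duality group of dimension $m$ is polycyclic of Hirsch length $m$. By Theorem
\ref{asph} it applies to every solvable subgroup of finite index in $\Gamma$.

Assume $(i)$. Then $\Gamma$ acts properly and cocompactly on $E$, with linear
parts in $O(2,n)$. According to \cite{AMS} such a group is virtually solvable.
Bieri's theorem yields $(ii)$. Clearly, $(ii)$ implies $(iii)$.

Assume $(iii)$. Since $N$ is free by Theorem \ref{asph}, it must be cyclic. A free
subgroup of $H$ lifts to $\Gamma$. Therefore the linear group $H$ has no
non-abelian free subgroup either, and the Tits alternative \cite{Ti} shows that
it is virtually solvable. This is $(iv)$.

Finally, assume $(iv)$. By Proposition \ref{kernel} the group $N$ is trivial, so
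$\Gamma\cong H$. After passing to a finite covering we may suppose that $H$ is
solvable and that its elements have determinant one. By Bieri's theorem $H$ is
polycyclic of Hirsch length $m$. Now (G3) gives $(i)$.
\qed

Virtually polycyclic groups are amenable, and amenable groups have no non-abelian
free subgroups. Moreover, amenability is invariant under quasi-isometries. Thus
we have

\begin{co}
A closed flat manifold of index two is complete if and only if its fundamental
group is amenable. If two such manifolds have quasi-isometric fundamental groups
and one of them is complete, then so is the other.
\end{co}

\begin{re}
{\rm
The hypothesis of (G3) includes a bound on the Hirsch length. For Kleinian
manifolds with solvable holonomy this bound was derived in \cite{DGH2} from the
properness of the action. In Theorem \ref{crit} the bound comes from asphericity
instead. Note that we need solvability of $\Gamma$. If only $H$ is solvable, then
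a kernel of infinite rank is not excluded by our arguments.}
\end{re}

\section{The case of signature $(2,2)$}\label{S4}

In dimension four we can also treat certain fundamental groups which do contain
free subgroups. We begin with two auxiliary results.

\begin{lm}\label{parallel}
If a closed flat manifold of signature $(2,2)$ carries a non-zero parallel vector
field $V$, then it is complete.
\end{lm}
\proof
Put $V^\flat=g(V,\cdot)$. If $g(V,V)\ne0$, then the parallel metric
$$g-\frac{2}{g(V,V)}\,V^\flat\otimes V^\flat$$
is Lorentzian up to sign and has the same Levi-Civita connection as $g$.
Carri\`ere's theorem \cite{Ca} shows that this connection is complete.

Now let $V$ be isotropic. The linear holonomy preserves the flag
$\RR V\subset V^\perp$ and acts on $V^\perp/\RR V$ through $O(1,1)$. Hence $H$ is
virtually solvable. By Theorem \ref{crit} it suffices to prove that $\hat M$ is
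simply connected.

We choose linear coordinates $u,v,a,b$ on $E$ such that
$$g=2\,du\,dv+da^2-db^2,\qquad V=\partial_v\ ,$$
and we regard them as functions on $\hat M$. We will apply the following remark
three times. If $f$ is a function on a manifold $Y$ and $X$ is a complete vector
field with $df(X)=1$, then the flow of $X$ identifies $Y$ with
$\RR\times f^{-1}(0)$.

First, the form $du=V^\flat$ is defined on $M$ and has no zeros. A vector field on
$M$ on which it takes the value $1$ lifts to a complete vector field on $\hat M$.
Thus $\hat M\cong\RR\times Y_1$, where $Y_1=\{u=0\}$.

Next, $du$ does not vanish on any fibre of $T_+$, because $V\notin T_-$. So
$T_+\cap\ker du$ is a line bundle. For a vector $X$ in it we have
$$g_0(X,X)=g(X,X)=da(X)^2-db(X)^2\ .$$
Hence this bundle has a unique section $X$ over $\hat M$ with $da(X)=1$, and
$g_0(X,X)\le1$. The vector field $X$ is complete and tangent to $Y_1$. We get
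$Y_1\cong\RR\times Y_2$, where $Y_2=\{u=a=0\}$.

Finally, $V$ is complete, tangent to $Y_2$, and $dv(V)=1$. Therefore
$Y_2\cong\RR\times Y_3$, where $Y_3=\{u=a=v=0\}$. The one-dimensional manifold
$Y_3$ is connected, and $b:Y_3\to\RR$ is a local diffeomorphism. It follows that
$Y_3$ is an interval, hence $\hat M\cong\RR^4$.
\qed

\begin{lm}\label{killing}
Every Killing vector field on a closed flat manifold of signature $(2,2)$ is
parallel.
\end{lm}
\proof
We may assume that (G2) applies. A Killing vector field on $M$ corresponds to an
$H$-invariant vector field $X(y)=By+c$ on $E$, where $B$ is skew-symmetric and
$c\in E$. The polynomial $\langle X,X\rangle$ is $H$-invariant, so it is constant
by (G2). Comparing degrees we see that $\im B$ is isotropic and that
$c\perp\im B$.

Assume that $B\ne0$. Since the rank of $B$ is even, $\im B$ is an isotropic plane.
As $\dim E=4$, this plane equals its orthogonal space. Thus $c\in\im B$. Then the
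zero set of $X$ is an $H$-invariant affine plane, which contradicts (G2). We
conclude that $B=0$.
\qed

\begin{theo}\label{centre}
Let $(M,g)$ be a closed flat manifold of signature $(2,2)$. If a subgroup of
finite index in $\Gamma$ has non-trivial centre, then $M$ is complete and $\Gamma$
is virtually polycyclic.
\end{theo}
\proof
By Theorem \ref{asph} the group $\Gamma$ is torsion-free, so the centre in
question is infinite. Passing to a finite covering we may therefore assume that
$\Gamma$ has a central element $\zeta\ne1$ and that (G2) applies. By Proposition
\ref{kernel} the centre of $N$ is trivial. Hence $\gamma:=\rho(\zeta)$ is a
non-trivial central element of $H$.

Let $A$ be the linear part of $\gamma$ and put $E_1:=\ker(A-1)^4$. This subspace
is preserved by the linear parts of all elements of $H$, so $H$ acts affinely on
$E/E_1$. On this quotient $A-1$ is invertible. Thus $\gamma$ has a unique fixed
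point in $E/E_1$, and this point is fixed by $H$. Its preimage is an
$H$-invariant affine subspace of $E$. Now (G2) shows that $E_1=E$, i.e.~$\gamma$
is unipotent.

Consequently, $\log\gamma$ is a non-zero Killing vector field on $E$. It is
$H$-invariant because $\gamma$ is central, so it defines a non-zero Killing vector
field on $M$. By Lemmas \ref{killing} and \ref{parallel} the manifold $M$ is
complete. The last assertion follows from Theorem \ref{crit}.
\qed

In the following application the circle action and the complex structure need not
be related to the metric in any way.

\begin{co}
Let $M$ be a closed four-manifold which admits an effective circle action or a
complex structure. Then every flat metric of signature $(2,2)$ on $M$ is complete.
\end{co}
\proof
Suppose that $M$ carries such a metric. Then $M$ is aspherical by Theorem
\ref{asph}. If the circle acts effectively on a closed aspherical manifold, then
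an orbit represents a central element of infinite order in the fundamental group
\cite{CR}. In this case Theorem \ref{centre} applies.

Now let $M$ be a complex surface. Being aspherical, it is minimal, and it is
neither ruled nor a Hopf surface. Its Euler characteristic vanishes by the
pseudo-Riemannian Gauss--Bonnet formula \cite{Ch}. By the classification of
surfaces (see \cite{BHPV}, and \cite{Te} for class VII) there remain three
possibilities: $M$ is finitely covered by a torus or a primary Kodaira surface,
$M$ is an Inoue surface, or $M$ is properly elliptic and all its reduced fibres
are smooth. In the first two cases $\Gamma$ is virtually solvable, and we use
Theorem \ref{crit}. In the last case the fundamental group of a generic fibre is
a subgroup $\ZZ^2\subset\Gamma$ which is central in a subgroup of finite index,
see \cite{W}. So we can use Theorem \ref{centre}.
\qed

\end{document}
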